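\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper,margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\pf}{{\rm perf}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}
\title[Surface singularities]{Surface singularities determined by their Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a normal surface singularity over an algebraically closed field of characteristic $p>0$ is determined, up to purely inseparable morphisms, by the absolute Galois group of its field of functions, and that every isomorphism between two such groups is geometric. In particular, this group decides whether the singularity is dominated by a smooth germ.
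\end{abstract}
\maketitle

\section{Introduction}
Let $(X,x)$ be a normal surface singularity and let $U=X\setminus\{x\}$. Over $\C$, the topology of $U$ detects whether $x$ is singular.

\begin{thm}[Mumford \cite{Mum}]
A normal complex surface germ for which $U$ is simply connected is smooth.
\end{thm}

By Flenner \cite{Fle}, it is enough to look at finite covers of $U$. In characteristic $p>0$, purely inseparable morphisms do not change the \'etale topology. The most one can ask of this topology is thus to recognize $X$ up to such morphisms, and to tell whether $X$ is dominated by the smooth germ $\widehat{\A}^2$. Artin \cite{Ar} proposed the finiteness of $\pi^{\rm et}(U)$ as a test for the latter. Esnault and Viehweg \cite{EV} worked with torsors under finite group-schemes instead. They obtained a finite morphism $\widehat{\A}^2\to X$ when their local Nori fundamental group-scheme is trivial, and smoothness apart from three cases. These were removed by Liedtke, Martin and Matsumoto \cite{LMM}.

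In this note we keep the \'etale topology, but we allow the covers to ramify along curves $C\subset X$. So we consider the absolute Galois group
$$G_K=\varprojlim_C\pi^{\rm et}(X\setminus C)$$
of the field of functions $K$ of $X$. Over $\C$, each group in this limit is a topological invariant of the pair $(X,C)$, and ignores its analytic moduli. In characteristic $p$ the situation is quite different.

Let $X=\Spec A$ and $X'=\Spec A'$ be complete normal surface singularities over algebraically closed fields of characteristic $p$. We show (Theorems \ref{thm:ring} and \ref{thm:main}) that {\it every isomorphism of profinite groups $G_K\cong G_{K'}$ is induced by an isomorphism of the perfections $A^{\pf}\cong A'^{\pf}$, unique up to Frobenius}. So the \'etale topology of $U$ recognizes every singularity up to purely inseparable morphisms (Corollary \ref{cor:topos}). It also follows that there is a finite morphism $\widehat{\A}^2\to X$ if and only if $G_K$ has an open subgroup isomorphic to the group of the smooth germ (Corollary \ref{cor:smooth}). We do not decide Artin's question itself, which concerns the quotient $\pi^{\rm et}(U)$ of $G_K$.

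The statement is modelled on the theorem of Neukirch and Uchida for global fields \cite[Chapter~XII]{NSW}. For function fields of dimension $\ge2$ over $\bar{\F}_p$, reconstruction is due to Bogomolov, Tschinkel and Pop \cite{BT}, \cite{Pop}, and the preprint \cite{OA} treats arbitrary algebraically closed ground fields. The reconstruction of schemes from their \'etale topos over finitely generated fields is studied in \cite{Vo}, \cite{CHW}. In those settings, functions are recovered by Kummer theory. In ours, $A^\times$ is divisible by all primes $\ell\neq p$, so Kummer theory sees only the divisor of a function. For local fields with finite residue field there are the theorems of Mochizuki \cite{Mo} and Abrashkin \cite{Ab}, in which the ramification filtration is part of the data. Here the residue field is algebraically closed and no filtration is given. That wild ramification yields rigidity over algebraically closed fields was discovered by Tamagawa \cite{Ta} for curves. The idea of measuring distances on Berkovich curves by the splitting loci of wild covers is found in Lepage's work \cite{Le}.

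The proof goes as follows. Valuation theory gives a bijection between the curves on $X$ and those on $X'$. By Baire's theorem, it is an isometry on certain small discs of curves (section 3). On such a disc, the radii on which Artin-Schreier classes split determine the multiplication. This yields an isomorphism of the perfected formal neighborhoods of one curve (section 4). Finally, the Mittag-Leffler obstruction in $H^2_{\fm}(A)$ forces this isomorphism to respect global functions (section 5).

\section{Local Artin-Schreier classes}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $A$ be a complete normal noetherian local $k$-algebra of dimension $2$, with maximal ideal $\fm$ and residue field $k$. We set $X=\Spec A$ and $U=X\setminus\{x\}$, where $x$ is the closed point, and call $(X,x)$ a {\it surface singularity}. We denote by $K$ the field of fractions, by $\bar K$ an algebraic closure, and set $G_K={\rm Aut}(\bar K/K)$.

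The set $|U|$ of closed points of $U$ is the set of irreducible curves on $X$. For $z\in|U|$, let $K_z$ be the completion of $K$ at $z$, with valuation ring $\sO_z$. Its residue field $k(z)$ is a field of Laurent series over $k$, with normalized valuation $\nu_z$.

We write $\Fr$ for the Frobenius, $\wp=\Fr-1$, and $H^1(L)=H^1(L,\Z/p)=L/\wp L$ for a field $L$. The class of $g$ is $[g]$. A class {\it splits} at $z$ if it vanishes in $H^1(K_z)$. It is {\it unramified} at $z$ if it lies in $H^1(k(z))\subset H^1(K_z)$. The {\it conductor} of a class in $H^1(k((t)))$ is the smallest pole order of a representative. Recall that $k[[t]]\subset\wp\, k((t))$.

\subsection{Discs}\label{ss:discs}
Given a curve on $X$, choose a desingularization \cite{Lip} on which its strict transform is regular and meets the exceptional divisor transversally, at a point $P$. Let $t,y_0\in\sO_P\subset K$ be equations of the exceptional divisor and of the curve. Then $\widehat{\sO}_P=k[[t,y_0]]$, and the curves on $X$ passing through $P$ are the closed points of the open unit disc over $F=k((t))$.

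By a {\it disc} we mean a subset $\Delta=\{|y|\le1\}$ of $|U|$, where $y=(y_0-a)/c$ with $a,c\in tk[[t]]$, $c\ne0$. Its {\it center} $o$ is the point $y=0$, and $K_o=F((y))$. Its {\it rational points}, those with $k(z)=F$, are identified with $k[[t]]$ by $y$. We write $|z-a|$ for $|y(z)-a|$, and $F\langle y\rangle$ for the Tate algebra. For $u=\sum c_jy^j$ we set $|u|_r=\max|c_j|r^j$.

We call $u=\sum u_{ij}t^iy^j\in F[y^{\pm1}]$ {\it reduced} if $u_{ij}=0$ whenever $(i,j)\in p\Z^2$ or $i,j\ge0$. Extracting $p$-th roots, one sees that every element of $F\langle y\rangle[1/y]$ differs from a reduced one by an element in the image of $\wp$ and an element of $k[[t]]\langle y\rangle$. So the two define the same class at every point of $\Delta$. Likewise, every class in $H^1(K_o)$ has a reduced representative in $F[y^{-1}]$. It is unique, since the lexicographically first exponent of a nonzero reduced element is negative and not divisible by $p$. It lies in $F$ if and only if the class is unramified.

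\begin{lem}\label{lem:approx}
Let $\Delta$ be a disc with center $o$.
\begin{itemize}
\item[1)] For $g\in F[y^{\pm1}]$, there is a class in $H^1(K)$ equal to $[g]$ at every point of $\Delta$.
\item[2)] If a class in $H^1(K)$ is unramified on $\Delta\setminus\{o\}$, there is a reduced $u$ such that it equals $[u]$ at every point of $\Delta$. If it is unramified on $\Delta$, then $u\in F[y]$.
\end{itemize}
\end{lem}
\begin{proof}
Let $h\in\sO_P$ be an equation of $o$, and choose $N$ with $t^Nh^Ng\in\widehat{\sO}_P$. The ring $\sO_P/h^N$ is finite over $A$, thus complete. Hence $\widehat{\sO}_P=\sO_P+h^N(t,y_0)^N\widehat{\sO}_P$, and $g\in K+k[[t]]\langle y\rangle$. This shows 1). For 2), apply Artin-Schreier theory to the Dedekind ring $F\langle y\rangle[1/y]$, respectively $F\langle y\rangle$.
\end{proof}

\begin{lem}\label{lem:circle}
Let $u$ be reduced and let $r=|t|^s$ with $s\in\Z_{(p)}$, $s\geq 0$.
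\begin{itemize}
\item[1)] If $[u]$ splits at $y=\lambda t^s$ for infinitely many $\lambda\in k^\times$, then $|u|_r\le1$.
\item[2)] Assume $s\in\Z$ and $|u|_r=|t|^{-M}$. Then $[u(a)]$ has conductor $\ge M-2$ for all $a$ in a nonempty open set of rational points with $|a|=r$.
\end{itemize}
\end{lem}
\begin{proof}
We only use that no exponent $(i,j)$ lies in $p\Z^2$. This persists if we extract a root of $t$ of order prime to $p$ and divide $y$ by $t^s$. So we may assume $s=0$.

One has $u(\lambda)\in\wp F$ if and only if $\sum_{e\ge0,\,j}(u_{mp^e,j}\lambda^j)^{1/p^e}=0$ for all $m<0$ prime to $p$. In this finite sum the exponents $j/p^e$ are distinct, as $p\nmid j$ when $e>0$. This shows 1).

For 2) we may assume $M>2$. Write $u=t^{-M}(u_0(y)+u_1(y)t+\cdots)$ and $a=\lambda+\lambda_1t+\cdots$. If $p\nmid M$, the conductor is $M$ as soon as $u_0(\lambda)\neq0$. If $p\mid M$, then $\partial_yu_0\ne0$, and the conductor is $M-1$ as soon as $\partial_yu_0(\lambda)\lambda_1+u_1(\lambda)\neq0$.
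\end{proof}

If a class splits at a rational point $a\ne0$, its {\it splitting radius} at $a$ is the supremum of the $s<|a|$ such that it splits on $|z-a|\le s$.

\begin{lem}\label{lem:radius}
Let $u\in F[y^{\pm1}]$, let $a\ne0$ be rational, and let $|u|_{|a|}\le M$. If $u(a)\in\wp F$ and $|a\,\partial_yu(a)|>M^{1/2}$, then the splitting radius of $[u]$ at $a$ is $|\partial_yu(a)|^{-1}$.
\end{lem}
\begin{proof}
The function $w=u-u(a)$ maps the disc $|y-a|<|a^2\partial_yu(a)|/M$ isomorphically onto an open disc of radius $|a\,\partial_yu(a)|^2/M>1$. The class $[w]$ splits where $|w|\le1$, but not at the points $w=t^{-1/n}$ with $p\nmid n$.
\end{proof}

\subsection{Frobenius}
\begin{lem}\label{lem:Fq}
Let $q=p^f$ and let $W$ be an $\F_q$-vector space with a $p$-linear endomorphism $\Fr$. If $n\in W$ and $\F_qn\subset\wp W$, then $n\in(\Fr^f-1)W$. In particular, if $W$ is a discretely valued field, then $n$ is integral or its pole order is divisible by $q$.
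\end{lem}
\begin{proof}
Let $(\lambda_i)$, $(\lambda_i^*)$ be bases of $\F_q/\F_p$ dual for the trace, and write $\lambda_in=\wp(e_i)$. Then
$(\Fr^f-1)\sum_i\lambda_i^*e_i=\sum_{j=0}^{f-1}\big(\sum_i\lambda_i^*\lambda_i^{p^j}\big)\Fr^jn=n.$
\end{proof}

\begin{lem}\label{lem:insep}
Let $L_0\subset L$ be an extension of complete discretely valued fields containing $\bar{\F}_p$. Assume that it is finite, or that both residue fields are algebraically closed. If $H^1(L_0)\to H^1(L)$ is surjective, then $L/L_0$ is finite and purely inseparable.
\end{lem}
\begin{proof}
Let $j_1,j_2$ be isometric embeddings of $L$ into a discretely valued field $\Omega$ which agree on $L_0$. The image of $j_1-j_2$ is an $L_0$-vector space contained in $\wp\Omega$. By Lemma \ref{lem:Fq} it consists of integral elements, so it is zero. This settles the first case. In the second case, $L_0=k_0((s))$ and $L$ is finite over $k_1((s))$, where $k_0\subset k_1$ are algebraically closed. A nontrivial automorphism of $k_1/k_0$ would give $j_1\ne j_2$. So $k_0=k_1$, and we are in the first case.
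\end{proof}

Let $o\in|U|$, with prime ideal $\fp\subset A$. The Hartshorne-Lichtenbaum theorem \cite[Theorem~3.1]{Ha} says that the functor $H^2_{\fp}$ vanishes. So $U\setminus\{o\}=\Spec R$ is affine, $\fp R=R$, and
\begin{equation}\label{eq:H}
H:=H^2_{\fm}(A)=H^1(U,\sO_U)=K_o/(R+\sO_o),
\end{equation}
compatibly with $\Fr$. The next lemma is in the spirit of \cite{HS}.

\begin{lem}\label{lem:H}
There is an integer $d$ such that $\fm^dn=0$ for all $n\in H$ with $\bar{\F}_pn\subset\wp H$. Moreover, $H^1(U,\Z/p)$ is finite.
\end{lem}
\begin{proof}
Let $\deg n$ be the least $i\geq 0$ with $\fm^in=0$. The kernel of $\Fr$ on $H$ is a quotient of $H^0(U,\Fr_*\sO_U/\sO_U)$. This is a finite $A$-module, since the sheaf is locally free. So the kernel is killed by some $\fm^c$, and $\deg n\le p^{-1}\deg(\Fr\, n)+c+1$. With $d=2c+2$ we get
\begin{equation}\label{eq:deg}
\deg n\le p^{-f}\deg(\Fr^fn)+d\quad\text{for all }f\geq 0.
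\end{equation}
The sets $W_i=\{e\in H:\deg(\Fr^je)\le d\text{ for }0\le j\le i\}$ are finite dimensional $k$-vector spaces. So for large $i$ they are equal to a fixed space $W$, which is stable under $\Fr$.

If $\bar{\F}_pn\subset\wp H$, then $n=\Fr^fe_f-e_f$ for every $f\geq1$ by Lemma \ref{lem:Fq}. By \eqref{eq:deg}, the degrees of $e_f$ and $\Fr^fe_f$ are at most $D=\max(\deg n,2d)$. By \eqref{eq:deg} again, $\deg(\Fr^je_f)\le d$ whenever $p^{f-j}>D$. So $e_f\in W$ for large $f$, and $n\in W$. Finally, $H^1(U,\Z/p)=H^{\Fr=1}$ lies in $W$, so it is finite.
\end{proof}

\section{Construction and properties of the correspondence between curves}
From now on, $(X',x')$ is a second surface singularity, over an algebraically closed field $k'$ of characteristic $p$, and
$$\sigma:G_K\to G_{K'}$$
is an isomorphism of profinite groups. Objects attached to $X'$ carry a prime. We denote by $\theta:H^1(K,-)\to H^1(K',-)$ the induced isomorphism. Everything we prove applies to $\sigma^{-1}$ as well. We fix an odd prime $\ell\neq p$.

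\subsection{Decomposition groups}
Let $V$ be the set of rank one valuations of $K$ which are nonnegative on $A$, up to equivalence. It consists of $|U|$ and of the valuations centered at $x$. For $h\in K$, let $|h(v)|$ be the $v$-adic absolute value of $h$ if $v$ is centered at $x$, and the absolute value of $h(z)\in k(z)\cup\{\infty\}$ if $v=z\in|U|$. The sets $\{|h|<1\}$ generate a compact Hausdorff topology, which makes $V$ the non-archimedean link of $(X,x)$, see \cite{Fa}.

With the notation of subsection \ref{ss:discs}, the points of $V$ specializing to $P$ form an open subset, the Berkovich open unit disc over $F$. This is a tree. We denote by $\zeta_{a,r}$ its point given by the sup norm on $|y-a|\le r$, where $a\in\bar F$ and $r\geq0$. The open sets $\{|y|<r\}$ form a basis of neighborhoods of $o$, and the only boundary point of $\{|y|<r\}$ is $\zeta_{0,r}$. In particular, $o$ is not an interior point of an arc in $V$.

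For an extension $\bar v$ of $v\in V$ to $\bar K$, let $D_{\bar v}\subset G_K$ be its decomposition group. Let $V^a\subset V$ be the set of $v$ for which the $\ell$-Sylow subgroups of $D_{\bar v}$ are not procyclic. By Abhyankar's inequality and ramification theory, $V^a$ consists of
\begin{itemize}
\item the points of $|U|$ and the valuations with value group isomorphic to $\Z^2$, for which the Sylow subgroup is $\Z_\ell^2$;
\item the valuations of exceptional curves, for which it is nonabelian with nontrivial center.
\end{itemize}
All $\zeta_{a,r}$ lie in $V^a$. We use two results from valuation theory.
\begin{itemize}
\item[(a)] If $\bar v\neq\bar w$ have rank one, then $D_{\bar v}\cap D_{\bar w}=1$ (F.~K.~Schmidt, see \cite[Theorem~4.4.1]{EP}).
\item[(b)] Let $L$ be a field. If an $\ell$-Sylow subgroup of $G_L$ is not procyclic and has a nontrivial closed abelian normal subgroup, then $L$ has a henselian valuation whose value group is not $\ell$-divisible \cite[Theorem~5.4.3]{EP}.
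\end{itemize}

\begin{prop}\label{prop:curves}
There is a unique bijection $z\mapsto z'$ from $|U|$ to $|U'|$ such that $\sigma$ maps the decomposition groups of $z$ onto those of $z'$. Given discs with centers $o$ and $o'$, there is an increasing homeomorphism $\mu$ between neighborhoods of $0$ in $[0,1]$ such that, for $r$ small,
$$|z|=r\quad\Longleftrightarrow\quad|z'|=\mu(r).$$
\end{prop}
\begin{proof}
We first construct a bijection $V^a\to V'^a$. Let $L/K$ be algebraic and as in (b), with henselian valuation $w$. Let $B$ be the integral closure of $A$ in $L$. It is strictly henselian, so $B^\times$ is $\ell$-divisible. An element $b\in B$ with $w(b)<0$ has the value of a unit, namely of $b$ or of $1+b$. Suppose that $B\sO_w=L$. Then for each nonzero $c\in B$ there is $b\in B$ with $w(b)<0$ and $w(bc)<0$. So the value group is $w(B^\times)$, a contradiction. Thus $B\sO_w$ defines a nontrivial coarsening of $w$. It has rank $\le2$, so it has a coarsening of rank one, which is henselian. Hence $G_L\subset D_{\bar v}$ for some $v\in V^a$.

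We apply this over $K'$ to the fixed field of $\sigma(D_{\bar v})$, for $v\in V^a$, and then to $\sigma^{-1}$. By (a), there is a unique $\bar v'$ with $\sigma(D_{\bar v})=D_{\bar v'}$. This gives the bijection $v\mapsto v'$.

Next let $K_1/K$ be a finite Galois extension, and let $S\subset V^a$ be a set no point of which splits completely in $K_1$. We claim that $v\mapsto v'$ is continuous on $S$. Take an ultrafilter on $S$ converging to $v_0\in S$. For $v\in S$, choose $\bar v$ and $\tau_v\in D_{\bar v}\setminus G_{K_1}$. Then $\tau=\lim\tau_v$ is not $1$. The $h\in\bar K$ with $|h(\bar v)|\le1$ for almost all $v$ form a valuation ring, which dominates $A$ and is stable under $\tau$. Let $\bar w$ be its coarsening of rank one, and $w=\bar w|_K$. If $|h(w)|<1$, then $h^{-1}$ is not in this ring. (For $w\in|U|$, this is because only one valuation ring of $k(w)$ dominates the image of $A$.) So the ultrafilter converges to $w$, and $w=v_0$. In the same way its image converges to some $w_1\in V'$ with $\sigma(\tau)\in D_{\bar w_1}$. By (a), $w_1=v_0'$. This proves the claim.

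The claim applies to each segment $\{\zeta_{a,r}:0\le r\le1\}$, with $K_1=K(t^{1/\ell^n})$ and $\ell^n>[F(a):F]$. It also applies to the open segment of monomial valuations for regular parameters $t_1,t_2$ at a closed point of a desingularization, with $K_1=K(t_1^{1/\ell})$. A valuation with value group $\Z^2$ lies on such a segment, as one sees by giving normal crossings to two functions with independent values. So its image is an interior point of an arc, and is not in $|U'|$. By symmetry and by the structure of the Sylow subgroups, $|U|$ is mapped onto $|U'|$.

The segment $\{\zeta_{0,r}\}$ is mapped to an arc starting at $o'$. So $\zeta_{0,r}$ goes to $\zeta'_{0,\mu(r)}$ for small $r$, with $\mu$ an increasing homeomorphism. A point $z$ with $|z|<r$ is joined to $o$ by two segments avoiding $\zeta_{0,r}$. Hence $|z'|<\mu(r)$. The converse holds by symmetry, and the proposition follows.
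\end{proof}

We obtain isomorphisms $\theta_z:H^1(K_z,-)\to H^1(K'_{z'},-)$ compatible with $\theta$. Let $o\in|U|$ be arbitrary, and choose discs with centers $o$ and $o'$. For $g\in F[y^{-1}]$, let $\Theta(g)\in F'[y'^{-1}]$ be the reduced representative of $\theta_o[g]$. The map $\Theta$ is additive. A global class which splits at $o'$ splits at all nearby points. So Lemma \ref{lem:approx} gives
\begin{equation}\label{eq:near}
\theta_z[g]=[\Theta(g)]\quad\text{in }H^1(K'_{z'}),\quad\text{for all }z\text{ near }o.
\end{equation}
The neighborhood depends on $g$. The next lemma makes it uniform in a family.

\begin{lem}\label{lem:uniform}
Let $m>0$ be prime to $p$. There are $r_0>0$, $0<\epsilon\le r_0^m$ and an integer $b$ such that, for all $c\in F$ with $|c|\le\epsilon$, the element $u_c=\Theta(cy^{-m})$ has the following properties.
\begin{itemize}
\item[1)] $u_c\in\bigoplus_{j=1}^bF'y'^{-j}$.
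\item[2)] $\theta_z[cy^{-m}]=[u_c]$ whenever $|z|\le r_0$.
\item[3)] For $0<r\le r_0$, one has $|u_c|_{\mu(r)}\le1$ if and only if $|c|\le r^m$.
\end{itemize}
\end{lem}
\begin{proof}
For $n$ large, let $\Lambda_n$ be the group of $c\in F$ such that $\theta_z[cy^{-m}]$ is unramified whenever $0<|z'|\le|t'|^n$. A global class ramifies at finitely many points, so $F=\bigcup\Lambda_n$. At a fixed $z\neq o$, the class $[cy^{-m}]$ is locally constant in $c$, so $\Lambda_n$ is closed. By Baire's theorem, some $\Lambda_n$ is open. Define $r_0$ by $\mu(r_0)=|t'|^n$, and choose $\epsilon\le r_0^m$ such that $\Lambda_n$ contains all $c$ with $|c|\le\epsilon$.

For such $c$, Lemma \ref{lem:approx} represents the classes $\theta_z[cy^{-m}]$, $|z|\le r_0$, by one reduced Laurent polynomial in $y'/t'^n$. It splits on $|z'|=|t'|^n$. By Lemma \ref{lem:circle}~1) it involves only negative powers of $y'$, so it is $u_c$. This gives 2). Then 3) follows from Lemma \ref{lem:circle}~1): each of the two conditions says that the class splits on $r\le|z|\le r_0$.

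By 3), the coefficients of $u_c$ are continuous in $c$. So the $c$ for which $u_c$ has pole order $\le b$ form a closed subgroup. By Baire's theorem it is open for some $b$, and we shrink $\epsilon$.
\end{proof}

\subsection{Distances}
We trivialize $\Z_\ell(1)$ over $k$ and $k'$, and write $\kappa(h)$ for the Kummer class of $h$ with coefficients in $\Z_\ell$. The group $H^1(K_o,\Z_\ell)$ is free on $\kappa(t)$ and $\kappa(y)$. The unramified classes are the multiples of $\kappa(t)$.

\begin{lem}\label{lem:tame}
For all $o\in|U|$, the map $\theta_o$ identifies the unramified classes in $H^1(K_o,\Z_\ell)$ with those in $H^1(K'_{o'},\Z_\ell)$.
\end{lem}
\begin{proof}
We choose the coordinates with $y\in K$ and $y'\in K'$, and write
$$\theta_o^{-1}\kappa(t')=\alpha\kappa(t)+\beta\kappa(y),\qquad\theta_o^{-1}\kappa(y')=\alpha_1\kappa(t)+\beta_1\kappa(y).$$
The matrix is invertible, and we have to show $\beta=0$. Modulo $\ell^n$, these relations hold at all $z\neq o$ close enough to $o$. We evaluate them on an element of the decomposition group on which the class of a uniformizer of $k(z)$ is $1$. We get, for some $\gamma_z\in\Z_\ell$,
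$$\gamma_z\nu_{z'}(t')\equiv\alpha\nu_z(t)+\beta\nu_z(y),\qquad\gamma_z\nu_{z'}(y')\equiv\alpha_1\nu_z(t)+\beta_1\nu_z(y)\pmod{\ell^n}.$$
Suppose $\beta\neq0$. Let $m\geq1$ be the least power of $\ell$ with $m\alpha/\beta\in\Z_\ell$. Let the integer $N$ tend to $+\infty$, and $\ell$-adically to $-m\alpha/\beta$. Let $z$ be the point $y^m=t^N$, so that $\nu_z(t)=m$ and $\nu_z(y)=N$. The first right hand side tends to $0$, and the second one to a nonzero limit. So $\nu_{z'}(y')/\nu_{z'}(t')$ is $\ell$-adically unbounded.

On the other hand, by Lemma \ref{lem:uniform} with $c=t^N$, the number $|z'|$ is the least radius at which $u_c$ has norm $\le1$. So $|z'|^j\in|F'^\times|$ for some $1\le j\le b$. This is a contradiction.
\end{proof}

\begin{defn}
A disc $\Delta$ is {\it matched} if $z\mapsto z'$ maps it onto a disc $\Delta'$, the center to the center and rational points to rational points, and if, for a suitable normalization of the absolute value of $F'$,
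$$|z'-a'|=|z-a|\quad\text{for all }z\in\Delta\text{ and all rational }a\in\Delta.$$
\end{defn}
Any rational point of a matched disc may be taken as its center. We do not require that all rational points of $\Delta'$ come from rational points of $\Delta$.

\begin{prop}\label{prop:matched}
Every disc over $F$ contains a matched disc over $F$.
\end{prop}
\begin{proof}
Shrinking the disc, we find $f'\in\fm'$ without zeros on its image. If $F'=k'((t'))$ belongs to a disc centered at a point $o'$ of this image, then
\begin{equation}\label{eq:degree}
\nu_{z'}(f')=\nu_{o'}(f')\,[k'(z'):F']\quad\text{for }z'\text{ near }o'.
\end{equation}
So $a\mapsto\nu_{a'}(f')$ is a lower semicontinuous function on $k[[t]]$ with values in $\Z$. By Baire's theorem it is constant near some point $o$, which we take as the center. We choose a disc with center $o'$. For $r$ small, $B=\{|z|<r\}$ is mapped onto $B'=\{|z'|<\mu(r)\}$. By \eqref{eq:degree}, rational points go to rational points.

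Let $a\in B$ be rational, with equation $h_a\in\sO_P$. By Lemma \ref{lem:tame}, the class $\theta\kappa(h_a)$ ramifies in $B'$ exactly at $a'$. Modulo $\ell^n$ it is the Kummer class of an element of $K'$, to which we apply Weierstrass preparation in $k'[[t',y_0']]$. On $B'$, the factors without zeros in $B'$ contribute multiples of $\kappa(t')$. So at all points of $B'$ we have
$$\theta\kappa(h_a)=\alpha_a\kappa(y'-a')+\beta_a\kappa(t'),\qquad\alpha_a\ne0,$$
first modulo each $\ell^n$, and then in the limit, as $\alpha_a$ and $\beta_a$ are determined at $a'$. In the same way $\theta\kappa(t)=\gamma\kappa(t')$ on $B'$.

If $h$ is a unit at $z$, then $\kappa(h)=\log_{|t|}|h(z)|\cdot\kappa(t)$ in $H^1(K_z,\Q_\ell)$. Hence, on $B\setminus\{a\}$, the number $\log_{|t'|}|z'-a'|$ is an affine function of $\log_{|t|}|z-a|$. Its coefficients are rational, as its values are. For $|z|>|a|$ one has $|z-a|=|z|$ and $|z'-a'|=|z'|$. So the coefficients do not depend on $a$, and the slope is positive. It remains to divide $y$ and $y'$ by $a_0$ and $a_0'$ for a rational point $a_0\neq0$ of $B$, and to normalize the absolute value.
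\end{proof}

\section{Residue fields and inertia}
\begin{defn}
A point $z\in|U|$ is {\it good} if there are an isomorphism of discretely valued fields $\phi_z:k(z)\to k'(z')$ and $\xi_z\in\F_p^\times$ such that $\theta_z[w]=\xi_z[\phi_z(w)]$ for all $w\in k(z)$. We then call $z'$ good as well.
\end{defn}
The notion is symmetric in $X$ and $X'$. At a good point, $\theta_z$ preserves the conductors of unramified classes.

\begin{lem}\label{lem:norm}
Let $\Delta$ be matched and let $r=|t|^{pn}$, $n\geq0$. Let $g\in F^p[y^{-1}]$ satisfy $|g|_r=|y\partial_yg|_r=M>1$. If $u\in F'[y'^{-1}]$ is reduced and $\theta_z[g]=[u]$ whenever $|z|=r$, then $|u|_r=M$.
\end{lem}
\begin{proof}
For all but finitely many $\lambda\in k^\times$, the point $a_0=\lambda t^{pn}$ satisfies $|a_0\partial_yg(a_0)|=M$. Then $g-g(a_0)$ maps $|y-a_0|<r$ isomorphically onto the open disc of radius $M$. We have $g(a_0)=e^p$ with $e\in F$ and $|e|<M$. So there is a rational $a$ with $|a-a_0|<r$ and $g(a)=e^p-e$. By Lemma \ref{lem:radius}, $[g]$ has splitting radius $r/M$ at $a$. Thus $[u]$ has splitting radius $r/M$ at rational points $a'$ lying in infinitely many residue classes of the circle $|y'|=r$. In particular $M'=|u|_r>1$.

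We divide $y'$ by a power of $t'$ so that this circle becomes the unit circle. The splitting radius is then $1/M$. As no exponent of $u$ is in $p\Z^2$, we have $M'=\max(|t'\partial_{t'}u|_1,|\partial_{y'}u|_1)$. Let $\delta=t'\,d/dt'$. Since $u(a')\in\wp F'$, the element
$$\delta(u(a'))=(t'\partial_{t'}u)(a')+\partial_{y'}u(a')\,\delta(a')$$
has absolute value $\le M'^{1/p}$. As $|\delta(a')|<1$, we get $|(t'\partial_{t'}u)(a')|<M'$ in infinitely many residue classes. Hence $|t'\partial_{t'}u|_1<M'$ and $|\partial_{y'}u|_1=M'$. So $|\partial_{y'}u(a')|=M'$ for almost all of our points, and Lemma \ref{lem:radius} gives $M'=M$.
\end{proof}

\begin{prop}\label{prop:good}
The rational points of a matched disc are good. So good points are dense among the rational points of any disc, on $X$ or on $X'$.
\end{prop}
\begin{proof}
The second assertion follows from the first and Proposition \ref{prop:matched}. For the first, it is enough to treat the center $o$.

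We construct an embedding $\phi:F\to F'$. Choose $r_0$ and $\epsilon$ as in Lemma \ref{lem:uniform} for both $m=1$ and $m=p+1$. Let $c\in F^p$ with $0<|c|\le\epsilon$. By Lemma \ref{lem:norm}, $|\Theta(cy^{-m})|_r=|c|r^{-m}$ for all $r\in|t|^{p\Z}$ with $r<|c|^{1/m}$. Looking at small $r$, we see that
$$\Theta(cy^{-m})=T_m(c)y'^{-m}+\rho_m(c),\qquad|T_m(c)|=|c|,$$
where $\rho_m(c)$ involves only the $y'^{-j}$ with $0<j<m$. The map $T_m$ is additive, and $\rho_1=0$. Looking at the largest such $r$, we get
\begin{equation}\label{eq:rho}
|\rho_m(c)|_r\le|c|r^{-m}\cdot\frac{r}{|t|^p|c|^{1/m}}\qquad\text{for }0<r\le|t|^p|c|^{1/m}.
\end{equation}
Fix $c$, let $a\in F^\times$ tend to $0$, and put $M=|c/a|$. The class of
$$g=cy^{-1}-ca^py^{-p-1}=c(y-a)^py^{-p-1}$$
splits on $|z-a|\le|a|M^{-1/p}$. So $u=\Theta(g)$ has splitting radius $\ge|a|M^{-1/p}$ at $a'$. Also $|u|_{|a|}\le M$ by \eqref{eq:rho}. Lemma \ref{lem:radius} now forces $|a'\partial_{y'}u(a')|\le M^{1/2}$. On the other hand, by \eqref{eq:rho},
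$$-a'\partial_{y'}u(a')=T_1(c)a'^{-1}-T_{p+1}(ca^p)a'^{-p-1}+O(M^{p/(p+1)}).$$
Both main terms have absolute value $M$. We conclude that
\begin{equation}\label{eq:key}
\lim_{a\to0}\frac{T_{p+1}(ca^p)}{T_1(c)\,a'^p}=1.
\end{equation}
For $w\in F^\times$ and $c$ small, we apply \eqref{eq:key} to the pairs $(cw^p,a)$ and $(c,wa)$, and find
$$\frac{T_1(cw^p)}{T_1(c)}=\lim_{a\to0}\Big(\frac{(wa)'}{a'}\Big)^p.$$
So the left hand side is a $p$-th power $\phi(w)^p$, which does not depend on $c$. It follows that $\phi$ is multiplicative. It is additive and isometric because $T_1$ is.

We show that $\phi$ induces $\theta_o$ up to a scalar. Let $w\in F^p$ and fix $M\in|t|^{p\Z}$ with $M>\max(1,|w|)$. For small $r\in|t|^{p\Z}$, we apply Lemma \ref{lem:norm} to $cy^{-1}-w$ with $|c|=Mr$. This is allowed by \eqref{eq:near} and Lemma \ref{lem:uniform}, and gives $|\Theta(w)|_r\le M$. So $\Theta(w)\in F'$. For small $a\in F^p$, $a\ne0$, the function $way^{-1}-w$ vanishes at $a$. Hence
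\begin{equation}\label{eq:xi}
[\Theta(w)]=[T_1(wa)/a']=[\lambda_a\phi(w)]\quad\text{in }H^1(F'),
\end{equation}
where $\lambda_a=T_1(a)/a'$ has absolute value $1$. Since $\Theta(w^p)=\Theta(w)$, we get $(\lambda_a^p-\lambda_a)\phi(w)^p\in\wp F'$ for small $a$. We apply this to the finitely many elements of $\F_qw$, with $q$ larger than the pole order of $\phi(w)^p$. By Lemma \ref{lem:Fq}, $|\lambda_a^p-\lambda_a|\le|w|^{-p}$ for small $a$. As $w$ is arbitrary, $\lambda_a$ tends to some $\xi\in\F_p^\times$ along a sequence $a\to0$. By \eqref{eq:xi}, $\theta_o[w]=\xi[\phi(w)]$ for all $w\in F^p$, and so for all $w\in F$.

We show that $\phi:H^1(F)\to H^1(F')$ is surjective. Let $w'\in F'$ with $|w'|>1$, and let $g\in F[y^{-1}]$ be reduced with $\theta_o[g]=[w']$. We apply Lemma \ref{lem:uniform} to $\sigma^{-1}$ and $m=1$. For small $c'\in F'$, it represents $\theta_z^{-1}[c'y'^{-1}]$ on a fixed neighborhood of $o$ by an element $g_{c'}$ of pole order $\le b$, with $|g_{c'}|_{|c'|}\le1$. For a small rational $a\neq0$, take $c'=w'a'$. Then $[g(a)]=[g_{c'}(a)]$ and $|g_{c'}(a)|\le|w'|^b$. So the conductor of $[g(a)]$ stays bounded as $a\to0$. By Lemma \ref{lem:circle}~2), $g\in F$.

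By Lemma \ref{lem:insep}, $\phi(F)=F'^q$ for a power $q$ of $p$. We set $\phi_o=\phi^{1/q}$.
\end{proof}

\begin{prop}\label{prop:wild}
For all $o\in|U|$, the map $\theta_o$ identifies the unramified classes in $H^1(K_o)$ with those in $H^1(K'_{o'})$.
\end{prop}
\begin{proof}
Choose discs with centers $o$ and $o'$. Let $w\in F$ have a pole of order $N>0$. By symmetry, it is enough to show $\Theta(w)\in F'$. Assume the contrary. By Lemma \ref{lem:circle}~2) and Proposition \ref{prop:good}, for each large $n$ there is a good rational point $z'$ with $|z'|=|t'|^n$ at which $[\Theta(w)]$ has conductor $e\ge n-O(1)$. Then $e$ is also the conductor of $[w]$ in $H^1(k(z))$. In the same way, Lemma \ref{lem:uniform} shows that all the classes $[c/y(z)]$ with $|c|\le\epsilon$ have conductor $\le bn$.

Write $k(z)=k((\pi))$, $d=\nu_z(t)$ and $sd=\nu_z(y)$. By Proposition \ref{prop:curves}, $s$ tends to infinity with $n$. Let $p^i$ be the largest power of $p$ which divides all the negative exponents in the $\pi$-expansion of $w$. Then
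$$e\le Nd/p^i.$$
Fix $C$ with $|t^Cw|\le\epsilon$, and put $h=t^C/y(z)$. One of the series $h$ and $hw$ has an exponent which is less than $\nu_z(h)+Nd=-(s-C-N)d$ and not divisible by $p^{i+1}$. Indeed, otherwise their quotient $w$ would be a $p^{i+1}$-th power modulo $k[[\pi]]$. We multiply this series by a general $\lambda\in k$. Then terms whose exponents differ by a factor which is a power of $p$ do not cancel modulo $\wp$. So the conductor is at least $(s-C-N)d/p^i$, and
$$bn\ge(s-C-N)\,e/N.$$
Thus $e/n$ tends to $0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:formal}
Let $o$ be the center of a matched disc. There are a finite purely inseparable embedding of discretely valued fields $\Psi:K'_{o'}\to K_o$ and $\eta\in\F_p^\times$ such that $\theta_o^{-1}[g]=\eta[\Psi(g)]$ for all $g\in K'_{o'}$.
\end{prop}
\begin{proof}
For rational $a\in\Delta$, put $\psi_a=\phi_a^{-1}:F'\to F$ and $\eta_a=\xi_a^{-1}$. Then $\pi_a=\psi_a(t')$ is a uniformizer of $F$. Let $h\in k'[[t']][y']$, and let $N$ be large and prime to $p$. By Proposition \ref{prop:wild} and Lemma \ref{lem:approx}, there is a reduced $u_{h,N}\in F[y]$ with
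$$u_{h,N}(a)=\eta_a\,\psi_a(h(a'))^p\,\pi_a^{-N}+\wp(e_a),\qquad e_a\in F,$$
for all rational $a$. By Lemma \ref{lem:circle}~2), $|u_{h,N}|_1\le|t|^{-N-2}$. So $e_a$ has pole order $\le(N+2)/p$. Now take $a\in k[[t^p]]$ and apply $\delta=t\,d/dt$. As $\delta(a)=0$, we obtain
$$(t\partial_tu_{h,N})(a)=\psi_a(h(a'))^p\cdot\eta_a\delta(\pi_a^{-N})-\delta(e_a),$$
and $\delta(\pi_a^{-N})$ has a pole of order exactly $N$. Taking $h=1$ and $a\in k$, we see that $t^{N+1}\partial_tu_{1,N}$ is a unit of $k[[t]]\langle y\rangle$. So the quotients $\partial_tu_{h,N}/\partial_tu_{1,N}$ lie in $F\langle y\rangle$. As $N\to\infty$, their values at $a\in k[[t^p]]$ tend uniformly to $\psi_a(h(a'))^p$. The norm of $F\langle y\rangle$ is the sup norm on $k$. So the quotients converge to an element $\Psi(h)\in F\langle y\rangle$, with
\begin{equation}\label{eq:Psi}
\Psi(h)(a)=\psi_a(h(a'))^p\qquad\text{for all }a\in k[[t^p]].
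\end{equation}
By \eqref{eq:Psi}, $\Psi$ is a ring homomorphism, $\Psi(t')$ is invertible in $F\langle y\rangle$, and $\Psi(y')$ is nonzero and vanishes at $0$. So $\Psi$ extends to an embedding $F'((y'))\to F((y))$. It is finite, since on residue fields it is $\psi_0^p$.

Choose $\eta$ such that, for infinitely many $n$, one has $\eta_{\lambda t^{pn}}=\eta$ for infinitely many $\lambda\in k^\times$. Let $g\in F'[y'^{-1}]$, and let $g_1\in F[y^{-1}]$ represent $\theta_o^{-1}[g]$. By \eqref{eq:near} and \eqref{eq:Psi}, the class of $g_1-\eta\Psi(g)$ splits at these points $\lambda t^{pn}$ for $n$ large. On a small disc around $o$, we replace this function by a reduced one. By Lemma \ref{lem:circle}~1), that one has norm $\le1$ on arbitrarily small circles, so it involves only positive powers of $y$. Hence $\theta_o^{-1}[g]=\eta[\Psi(g)]$. The same holds for $g\in y'F'[[y']]$, both sides being zero. In particular $\Psi$ is surjective on $H^1$, and it is purely inseparable by Lemma \ref{lem:insep}.
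\end{proof}

\section{The Theorems}
In this section $(X,x)$ and $(X',x')$ are surface singularities over arbitrary algebraically closed fields $k$ and $k'$ of characteristic $p>0$. We write $A^{\pf}=\bigcup_nA^{1/p^n}$ for the perfection. Ring homomorphisms are not required to be linear over a ground field.

\begin{thm}\label{thm:ring}
Let $\sigma:G_K\to G_{K'}$ be an isomorphism of profinite groups.
\begin{itemize}
\item[1)] There is a finite purely inseparable embedding $\Phi:A\to A'$ which induces the bijection $z\mapsto z'$ of Proposition \ref{prop:curves}.
\item[2)] An isomorphism $A^{\pf}\to A'^{\pf}$ which induces this bijection is unique up to an integral power of Frobenius.
\end{itemize}
\end{thm}
\begin{proof}
We show 1). By Proposition \ref{prop:matched} there is a matched disc. Let $o$, $\Psi$ and $\eta$ be as in Proposition \ref{prop:formal}. There are a power $q$ of $p$ and an embedding $\Phi:K_o\to K'_{o'}$ such that $\Psi\Phi$ and $\Phi\Psi$ are the $q$-th power maps. Then $\theta_o[g]=\eta^{-1}[\Phi(g)]$. Let $U\setminus\{o\}=\Spec R$ and $U'\setminus\{o'\}=\Spec R'$.

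For $g\in R'$, the class $\theta^{-1}[g]$ is unramified on $\Spec R$ by Proposition \ref{prop:wild}. So it is the class of an element of $R$, and $\Psi(R')\subset R+\wp K_o$. As $\Psi(R')$ is an $\bar{\F}_p$-vector space, Lemma \ref{lem:H} applies to its image in \eqref{eq:H}. The same holds for $\Phi$. So there is an integer $d$ with
\begin{equation}\label{eq:ML}
\fm^d\,\Psi(R')\subset R+\sO_o,\qquad\fm'^d\,\Phi(R)\subset R'+\sO_{o'}.
\end{equation}
Let $f\in\fm^d$ and $h\in\fm'^d$ be nonzero. For $u\in R$ we have $h\Phi(u)\in R'+\sO_{o'}$. We apply $\Psi$, multiply by $f$ and use \eqref{eq:ML} again. This gives
$$f\Psi(h)u^q\in R+\sO_o\qquad\text{for all }u\in R.$$
Since $\fp R=R$, for every $N$ we can write $1=\sum u_i^qw_i^q$ with $u_i\in R$ and $w_i\in\fp^N$. Hence $f\Psi(h)\in R+\fp^N\sO_o$. As $f\Psi(h)\in\sO_o$ and $R\cap\sO_o=A$, the element $f\Psi(h)$ lies in the closure of $A$ in $\sO_o$. By Chevalley's lemma, the symbolic powers of $\fp$ tend to zero $\fm$-adically in the complete ring $A$. So $A$ is closed in $\sO_o$, and $\Psi(h)\in K$.

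Thus $\Psi(K')\subset K$, and likewise $\Phi(K)\subset K'$. The ring $A$ is generated by its units, and $A^\times=\bigcap_n(K^\times)^{\ell^n}$. So $\Phi(A)\subset A'$ and $\Psi(A')\subset A$. Therefore $A'^q\subset\Phi(A)\subset A'$, and $\Phi$ is finite and purely inseparable. It induces a bijection $|U|\to|U'|$ which maps $o$ to $o'$.

For $g\in R$, the class $\theta[g]-\eta^{-1}[\Phi(g)]$ is unramified on $U'$. By Lemma \ref{lem:H} it lies in a finite group. Let $z\ne o$, and let $z_1\neq o$ be the point which $\Phi$ maps to $z'$. If $g$ vanishes at $z$, then $\theta[g]$ splits at $z'$. So for such $g$ the classes $[g(z_1)]$ form a finite set. If $z_1\neq z$, they fill the infinite group $H^1(k(z_1))$, by the Chinese remainder theorem. So $z_1=z$. This proves 1).

We show 2). Let $\alpha$ be an automorphism of $A^{\pf}$ which fixes every point of $|U|$. Let $z\in|U|$, and let $g\in A$ have a simple zero at $z$. Then $\alpha(g)=ug^m$, where $u$ is a unit at $z$ and $m\in p^{\Z}$. Let $h\in A$ and $f\in\fm$ be nonzero at $z$. On a disc with center $z$, Hensel's lemma gives rational zeros $z_N$ of $g-hf^N$ which tend to $z$ as $N\to\infty$. The function $\alpha(g-hf^N)$ also vanishes at $z_N$. So
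$$\frac{uh^m}{\alpha(h)}(z_N)=\Big(\frac{\alpha(f)}{f^m}(z_N)\Big)^N=\Big(\frac{\alpha(f)}{f^m}(z)\Big)^N(1+\varepsilon_N),$$
where $\varepsilon_N\to0$ by the ultrametric inequality. Hence the value of $uh^m/\alpha(h)$ at $z$ does not depend on $h$. Comparing with $h=1$, we get $\alpha(h)(z)=h(z)^m$ for all $h\in A$. In particular $\alpha$ acts on the residue field $k$ by the $m$-th power, so $m$ does not depend on $z$. Then $\alpha(h)-h^m$ vanishes on all of $|U|$, and is zero.
\end{proof}

\begin{thm}\label{thm:main}
For every isomorphism of profinite groups $\sigma:G_K\to G_{K'}$, there is an isomorphism of fields $\bar\Phi:\bar K\to\bar K'$ such that
$$\bar\Phi(A^{\pf})=A'^{\pf}\qquad\text{and}\qquad\sigma(\tau)=\bar\Phi\,\tau\,\bar\Phi^{-1}\quad\text{for all }\tau\in G_K.$$
It is unique up to an integral power of Frobenius. In particular,
$${\rm Out}(G_K)={\rm Aut}(A^{\pf})/\Fr^{\Z}.$$
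\end{thm}
\begin{proof}
We fix $\Phi$ as in Theorem \ref{thm:ring}. Let $K_1/K$ be a finite Galois extension, and let $K_1'/K'$ correspond to it by $\sigma$. The integral closures $A_1$ and $A_1'$ define surface singularities over $k$ and $k'$. Theorem \ref{thm:ring}, applied to the restriction of $\sigma$, gives $\Phi_1:A_1^{\pf}\to A_1'^{\pf}$. At all levels, the bijection between curves is induced by the same equivariant bijection $\bar v\mapsto\bar v'$.

So for $\tau\in G_K$, the isomorphisms $\sigma(\tau)^{-1}\Phi_1\tau$ and $\Phi_1$ induce the same map on curves, and differ by a power of Frobenius. This power is trivial, since $\tau$ and $\sigma(\tau)$ act trivially on the residue fields. Thus $\Phi_1$ is equivariant. It restricts to an isomorphism $A^{\pf}\to A'^{\pf}$ inducing $z\mapsto z'$, and we normalize it so that this restriction is $\Phi$. By Theorem \ref{thm:ring}~2), the normalized $\Phi_1$ are compatible. They define $\bar\Phi$.

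Any $\bar\Phi$ as in the theorem transports decomposition groups as $\sigma$ does. So it induces $z\mapsto z'$ at all levels, and uniqueness follows from Theorem \ref{thm:ring}~2).
\end{proof}

\begin{cor}\label{cor:topos}
The following conditions are equivalent.
\begin{itemize}
\item[1)] The profinite groups $G_K$ and $G_{K'}$ are isomorphic.
\item[2)] The \'etale topoi of $U$ and $U'$ are equivalent.
\item[3)] The \'etale topoi of $X$ and $X'$ are equivalent.
\item[4)] There is a finite universal homeomorphism of schemes $X'\to X$.
\end{itemize}
They imply $k\cong k'$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:ring}, 1) implies 4), which gives $k\cong k'$. By the topological invariance of the \'etale site \cite[VIII,~1.1]{SGA4}, 4) implies 2) and 3). Either topos determines its geometric generic point and the automorphism group $G_K$ of this point \cite[VIII,~7.9]{SGA4}, with the topology given by the action on stalks. So each of 2) and 3) implies 1).
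\end{proof}

We finally return to the singularities dominated by $\widehat{\A}^2=\Spec k[[u,v]]$. Let $k((u,v))$ be the field of fractions of $k[[u,v]]$.

\begin{cor}\label{cor:smooth}
Let $(X,x)$ be a surface singularity over $k$.
\begin{itemize}
\item[1)] There is a finite purely inseparable $k$-morphism $\widehat{\A}^2\to X$ if and only if $G_K\cong G_{k((u,v))}$.
\item[2)] There is a finite $k$-morphism $\widehat{\A}^2\to X$ if and only if $G_K$ has an open subgroup isomorphic to $G_{k((u,v))}$.
\end{itemize}
\end{cor}
\begin{proof}
The conditions are necessary by Galois theory. If $G_K\cong G_{k((u,v))}$, then by Theorem \ref{thm:ring} the ring $A$ has a finite purely inseparable extension which is a complete regular local ring. With the $k$-structure coming from $A$, its residue field is $k$, so it is $k$-isomorphic to $k[[u,v]]$. This shows 1). For 2), we apply 1) to the normalization of $X$ in the fixed field of the open subgroup.
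\end{proof}

\end{document}
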